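# Certifying the edges of a Gaussian graphical model without assuming sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which edges of an estimated Gaussian graphical model can be trusted when the number of variables $p$ exceeds the sample size $n$. We give a polynomial time confidence bound for the number of false edges, valid in finite samples and simultaneously along the graphical lasso path. It assumes a known lower bound on the eigenvalues of the covariance matrix and nothing about the graph.

We then determine when such a bound can be useful. For a graph of degree $d$ with $s$ edges of detectable strength $\theta\lesssim 1/d$, the edges can be certified when $s\gg pd/(n\theta)^2$, and in general they cannot when $s\ll pd/(n\theta)^2$. Above this transition, the method attains the Benjamini–Hochberg threshold, constant included, for $d\ll\sqrt{n/\log p}$. It works for edges of order $\sqrt{\log p/n}$ at degrees up to order $n/\log p$.

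## 1. Introduction

This paper is about the significance of the edges in an estimated dependence graph. The data are $n$ independent draws from $N_p(0,\Sigma)$, and the graph $G$ joins $i$ and $j$ when $\Theta_{ij}\neq0$, where $\Theta=\Sigma^{-1}$. The graphical lasso (Friedman, Hastie and Tibshirani, 2008) maximizes
$$\log\det\Theta-\operatorname{tr}(S\Theta)-\rho\sum_{i\ne j}|\Theta_{ij}|,$$
with $S$ the sample covariance or correlation matrix. Lowering $\rho$ produces a path of graphs, and one must decide how far along it to go.

G'Sell, Taylor and Tibshirani (2013) attached a statistic to each knot at which two connected components merge. They derived its limiting null distribution when the signal is confined to a fixed set of variables. Their test is silent about edges inside a component, and they named stopping rules as the eventual goal.

Later work has followed three lines.

- Sequential and selective tests ask whether the current model contains the truth (Fithian et al., 2015; G'Sell et al., 2016), or whether a selected group is independent of the rest (Saha, Witten and Bien, 2022). These tests do not count the false edges already selected. Selective intervals for edges are asymptotic (Taylor and Tibshirani, 2018; Guglielmini, Claeskens and Panigrahi, 2025).
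- Drton and Perlman (2007) and Li and Maathuis (2021) control the false discovery rate (FDR) over edges in finite samples. They need $n$ to be at least about $p$.
- For $p\gg n$, Liu (2013), Ren et al. (2015) and Janková and van de Geer (2015) give asymptotic guarantees. They assume bounded eigenvalues and a degree $d$ below $\sqrt n$ by logarithmic factors.

For a single parameter, a restriction of this last kind cannot be avoided. The minimax error for one entry of $\Theta$ includes a term $d\log p/n$ (Ren et al., 2015). Without sparsity, a single regression coefficient can be untestable (Bradic, Fan and Zhu, 2022).

We show that this obstruction disappears for the *proportion* of false edges. Hidden dense dependence can imitate a few edges, but it becomes visible when it imitates many. Assuming only $\Sigma\succeq I$, we control the false discovery proportion in finite samples for every $p$ and every graph. We also find the number of edges at which this becomes possible with high power. To our knowledge, these are the first such results for $p\gg n$.

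Several ingredients are borrowed. The corrected estimator is that of Janková and van de Geer (2015). Bounding an estimation error by a holdout $U$-statistic follows Robins and van der Vaart (2006) and Nickl and van de Geer (2013); see Cai and Ma (2013) for covariance matrices. Liu, Mukherjee and Robins (2020) use such statistics to detect second order bias. The simultaneous bounds are in the style of Goeman and Solari (2011). Our lower bounds build on the dense mixtures of Ingster, Tsybakov and Verzelen (2010) and Bradic, Fan and Zhu (2022). The new steps are the reduction of the false edge count to one degree-weighted quadratic functional, and a lower bound showing that this reduction loses nothing in order.

Section 2 defines the bound. Section 3 proves its validity and derives a stopping rule. Section 4 treats power, and Section 5 gives the matching impossibility results. Section 6 discusses limitations. Supporting lemmas are in the Appendix.

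## 2. Error control along the graphical lasso path

### 2.1 False edges and the noise floor

We report pairs $ij$ together with signs $\sigma_{ij}\in\{\pm1\}$. A reported pair is *false* if $\sigma_{ij}\Theta_{ij}\le0$, so both non-edges and sign errors count. The false discovery proportion (FDP) is the fraction of reported pairs that are false, and is zero for an empty report. The *strength* of a pair is $|\psi_{ij}|$, where $\psi_{ij}=\Theta_{ij}/\sqrt{\Theta_{ii}\Theta_{jj}}$. This is the absolute partial correlation.

Our only assumption for validity is the *noise floor*
$$\Sigma\succeq I.\tag{1}$$
Any known positive diagonal lower bound reduces to (1) by rescaling. For example, (1) holds if each variable includes independent measurement error of known variance and is expressed in units of that error. An unknown mean can be removed by an orthogonal transformation, at the cost of one observation.

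We write $|\cdot|$ for the Euclidean norm or the size of a set, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_F$ for the Frobenius norm. The $i$th column of $\Theta$ is $\Theta_i$.

### 2.2 The holdout bound

Hold out $m$ observations $X_1,\dots,X_m$. From the other $n-m$, compute by any method a *proposal*, consisting of:

- a set $H$ of pairs, with signs $\sigma_{ij}$;
- a $p\times p$ matrix $A$ with columns $a_i$, meant to approximate $\Theta$;
- numbers $t>0$ and $\beta\in(0,1)$.

We first check each proposed pair on the holdout. Let
$$\hat\Gamma=\frac1m\sum_{r=1}^mA^\top X_rX_r^\top A,\qquad \epsilon_m=\frac{\sqrt2+\sqrt{2\log(2/\beta)}}{\sqrt m},\qquad \eta=(1-\epsilon_m)^{-2}-1.$$
The *confirmed* pairs are
$$\mathcal C=\Big\{ij\in H:\ \sigma_{ij}(A_{ij}+A_{ji}-\hat\Gamma_{ij})\ge t+\eta\sqrt{\hat\Gamma_{ii}\hat\Gamma_{jj}}\Big\}.$$
If $\epsilon_m\ge1$, we take $\mathcal C=\emptyset$.

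A confirmed pair can still be false, because the statistic is biased when $A\ne\Theta$. The second step measures the total effect of this bias. Let $k_i$ be the degree of $i$ in $H$. Put $\omega_i=0$ if $k_i=0$. Otherwise put
$$t_i=\max\Big(0,\min_{j:\,ij\in H}\sigma_{ij}A_{ji}\Big),\qquad \omega_i=\min\Big(\frac{k_i}{t},\frac1{t_i^2}\Big),$$
with $1/0=\infty$. With $\Omega=\operatorname{diag}(\omega_i)$, define
$$Y_r=\Omega^{1/2}A^\top X_r,\qquad \xi_r=X_rY_r^\top-\Omega^{1/2},\qquad \hat Q=\frac1{m(m-1)}\sum_{r\ne r'}\operatorname{tr}(\xi_r^\top\xi_{r'}).$$
Let $\hat\nu_X$ and $\hat\nu_Y$ be the averages of $(X_{2r-1}^\top X_{2r})^2$ and $(Y_{2r-1}^\top Y_{2r})^2$ over $r\le\lfloor m/2\rfloor$, and set $\hat\nu=2\sqrt{\hat\nu_X\hat\nu_Y}$. The bound at confidence level $1-\alpha$ is
$$\bar V=\frac{3\beta|H|}{\alpha}+2\hat Q+\frac{27\,\hat\nu}{\alpha(m-1)}.$$
Given a target $q\in(0,1)$, *we report $\mathcal C$ if $\bar V\le q|\mathcal C|$, and report nothing otherwise.*

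### 2.3 Example

The power results below require
$$\frac{s\,(n\theta)^2}{p\,d}\longrightarrow\infty,\tag{2}$$
where $s$ edges have strength at least $\theta$ and $d$ bounds the degree.

For a chain, a lattice or a regular graph on all the variables, with every edge of strength at least $\theta$, we have $s\asymp pd$. Then (2) says only that $n\theta\to\infty$, which holds for any detectable edge. For such graphs, dropping the sparsity assumption is asymptotically free, even when $p$ is nearly exponential in $n$.

At the other extreme, suppose a fixed number of edges of fixed strength lie among independent noise variables. Then (2) says $p=o(n^2)$. Section 5 shows that this order cannot be improved.

## 3. Behavior under an arbitrary graph

Condition on the proposal, and define
$$g_i=\Sigma a_i-e_i,\qquad \Gamma=A^\top\Sigma A,\qquad D_{ij}=g_i^\top\Theta g_j,\qquad Q=\sum_i\omega_i|g_i|^2,$$
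where $e_i$ is the $i$th coordinate vector. Expanding $D_{ij}$ gives
$$A_{ij}+A_{ji}-\Gamma_{ij}=\Theta_{ij}-D_{ij}.\tag{3}$$
Thus $-D$ is the bias of the statistic used in $\mathcal C$. It depends on the unknown $\Theta$. The quantity $Q$ is a polynomial in $\Sigma$, and $\hat Q$ estimates it without bias.

**Theorem 1.** *Let $\alpha\in(0,1)$ and $m\ge150\log(6/\alpha)$. For every $p$, every proposal and every $\Sigma\succeq I$, with probability at least $1-\alpha$ the set $\mathcal C$ contains at most $\bar V$ false pairs. Consequently the report satisfies $\mathbb P(\mathrm{FDP}>q)\le\alpha$ and $\mathrm{FDR}\le q+\alpha$.*

*Proof.* Call $ij\in H$ *covered* if $|\hat\Gamma_{ij}-\Gamma_{ij}|\le\eta(\hat\Gamma_{ii}\hat\Gamma_{jj})^{1/2}$. By Lemma 1 and Markov's inequality, at most $3\beta|H|/\alpha$ pairs are uncovered, except on an event of probability $\alpha/3$.

We claim that at most $Q$ pairs are at once confirmed, covered and false. For such a pair, (3) gives $\sigma_{ij}(\Theta_{ij}-D_{ij})\ge t$, while $\sigma_{ij}\Theta_{ij}\le0$. Since $0\prec\Theta\preceq I$,
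$$t\le|D_{ij}|\le|g_i|\,|g_j|.$$
So one endpoint, say $i$, has $|g_i|^2\ge t$. If $f_i$ is the number of false pairs of $H$ at $i$, the count is therefore at most
$$\sum_if_i\,\mathbb 1\{|g_i|^2\ge t\}.$$

Each term can be bounded in two ways. Since $f_i\le k_i$, it is at most $k_i|g_i|^2/t$. Also, if $t_i>0$, every false pair $ij$ has $\sigma_{ij}(A_{ji}-\Theta_{ji})\ge t_i$. As $a_i-\Theta_i=\Theta g_i$,
$$f_it_i^2\le|\Theta g_i|^2\le|g_i|^2.$$
Hence the $i$th term is at most $\omega_i|g_i|^2$, which proves the claim.

Let $\nu=\|\Sigma\|_F\|\Omega^{1/2}\Gamma\Omega^{1/2}\|_F$. Lemma 2 with $\delta=\alpha/3$ gives
$$Q\le2\hat Q+\frac{27\nu}{\alpha(m-1)},$$
except on an event of probability $\alpha/3$. By Lemma 3, $\nu\le\hat\nu$ except on an event of probability $2e^{-\lfloor m/2\rfloor/72}\le\alpha/3$. Outside these three events, $\mathcal C$ has at most $\bar V$ false pairs, and the report has $\mathrm{FDP}\le q$. ∎

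Now run the graphical lasso on the training data, down to any chosen penalty. Let $H_1\subset H_2\subset\dots\subset H$ be the sets of edges that have entered by successive knots, with their signs at entry. Edges inside a connected component are included.

**Corollary 1.** *Under the conditions of Theorem 1, with probability at least $1-\alpha$,*
$$\mathrm{FDP}(H_k)\le\frac{|H_k\setminus\mathcal C|+\bar V}{|H_k|}\qquad\text{for all }k.$$
*In particular, stopping at the last knot where the right side is at most $q$, and reporting nothing if there is none, gives $\mathbb P(\mathrm{FDP}>q)\le\alpha$.*

*Proof.* A false pair of $H_k$ is either outside $\mathcal C$ or a false pair of $\mathcal C$. ∎

## 4. Behavior under sparse graphs

In this section $\alpha$, $q$ and $B\ge 1$ are fixed, $I\preceq\Sigma\preceq BI$, and $G$ has maximum degree at most $d$, with $d\ge1$. Let $E_\theta$ be the set of edges of strength at least $\theta$, and suppose $|E_\theta|\ge s\ge1$. The proposals are tuned using $B$, $d$, $s$ and $\theta$. Wrong values affect only the power, since Theorem 1 holds for every proposal. Constants may depend on $B$. Note that $1/B\le\Theta_{ii}\le1$.

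Both proposals start from the columns $\hat a_i$ of the CLIME estimator (Cai, Liu and Luo, 2011), with tuning constant $\lambda\asymp\sqrt{\log p/n}$. Lemma 5 describes these columns. Both take $\beta=1/(mt^2)$.

Both proposals also *prune* a preliminary set $H_0$, by deleting every pair at a vertex of degree above $2d$. More than half the pairs at such a vertex are non-edges of $G$. So if $H_0$ contains $N$ non-edges, pruning deletes at most $4N$ pairs.

### 4.1 Degrees below $\sqrt{n/\log p}$

Put
$$\theta_s=\sqrt{\frac{2\log(p^2/s)}{n}}.$$
To first order, this is where the Benjamini–Hochberg rule would cut if it made $s$ discoveries from exactly normal statistics with standard error $n^{-1/2}$.

**Theorem 2.** *Fix $\varepsilon\in(0,1]$. Suppose $n\to\infty$, $p\ge n$, $d^2\log p=o(n)$, $\theta\ge(1+\varepsilon)\theta_s$, and (2) holds. There is a polynomial time proposal, with $m=o(n)$, for which the fraction of $E_\theta$ reported with the correct sign tends to $1$ and the FDP tends to $0$, both in probability.*

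*Proof.* Eventually $s\le pd\le p^{3/2}$, so $\theta\ge\sqrt{\log p/n}$ and $n\theta^2\to\infty$. By (2), we can choose $m=o(n)$ with
$$m\theta^2\to\infty,\qquad \frac{s(m\theta)^2}{pd}\to\infty.$$
Let $S$ be the training covariance matrix, and work on the event of Lemma 5. The corrected estimator $T_{ij}=e_j^\top\hat a_i+e_i^\top\hat a_j-\hat a_i^\top S\hat a_j$ satisfies, uniformly in $i$ and $j$,
$$T_{ij}=\Theta_{ij}-W_{ij}+O(d\lambda^2),\qquad W_{ij}=\Theta_i^\top(S-\Sigma)\Theta_j,\qquad |W_{ij}|\le\lambda.\tag{4}$$
Since $d\lambda\to0$, the remainder is $o(\lambda)$, and hence $o(\theta)$.

*The matrix $A$.* Obtain $A$ from $T$ by setting to zero the off-diagonal entries of size at most $2\lambda$. For large $n$, the matrix $A-\Theta$ is symmetric, is supported on $G$ and the diagonal, and has entries of size at most $4\lambda$. Hence $\|A-\Theta\|\le4\lambda(d+1)\to0$, so $\|A\|\le2$. Also
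$$\max_i|g_i|^2\le16B^2\lambda^2(d+1)=o(\theta).\tag{5}$$

*The set $H$.* Let $\hat\psi_{ij}=T_{ij}/\sqrt{T_{ii}T_{jj}}$ and $\bar W_{ij}=W_{ij}/\sqrt{\Theta_{ii}\Theta_{jj}}$. By (4), uniformly,
$$\hat\psi_{ij}=(1+o(1))(\psi_{ij}-\bar W_{ij})+o(\theta).$$
Put
$$\tau=\frac{1+\varepsilon/2}{1+\varepsilon}\,\theta,\qquad \delta=\frac{\varepsilon}{12},\qquad t=\frac{\delta\theta}{2B}.$$
Let $H_0=\{ij:|\hat\psi_{ij}|\ge\tau\}$, with $\sigma_{ij}=\operatorname{sign}\hat\psi_{ij}$. Prune it to obtain $H$.

Call $ij\in H_0$ *bad* if $\sigma_{ij}\psi_{ij}\le\delta\theta$. Every false pair is bad. For large $n$, a bad pair has
$$|\bar W_{ij}|\ge\tau-\delta\theta-o(\theta)\ge(1+\varepsilon/4)\theta_s.$$
It also has $|\psi_{ij}|\le\delta$. Otherwise its sign would be wrong, forcing $|\bar W_{ij}|\ge\delta$, whereas $|\bar W_{ij}|\le B\lambda\to0$.

The variable $\bar W_{ij}$ is an average of $n-m$ independent centered products of standard normals, each with variance $1+\psi_{ij}^2$. Since $\theta_s\to0$, Bernstein's inequality shows that for $|\psi_{ij}|\le\delta$,
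$$\mathbb P\big(|\bar W_{ij}|\ge(1+\varepsilon/4)\theta_s\big)\le2\exp\Big(-\frac{(1+\varepsilon/4)^2-o(1)}{1+\delta^2}\log\frac{p^2}{s}\Big)\le2\Big(\frac s{p^2}\Big)^{1+\varepsilon/4}.$$
Summing over pairs shows that there are $o_P(s)$ bad pairs. Pruning therefore deletes $o_P(s)$ pairs.

An edge of $E_\theta$ belongs to $H_0$ with the correct sign unless $|\bar W_{ij}|\ge(\theta-\tau)/2$. By Chebyshev's inequality, this has probability $O(1/(n\theta^2))\to0$. So $H$ contains all but $o_P(|E_\theta|)$ of these edges, and $|H|\ge s/2$ with probability tending to one.

*The holdout.* The conditions of Lemma 4 now hold. By (5),
$$Q\le\frac{2|H|}{t}\max_i|g_i|^2=o(|H|),\qquad \max_{i,j}|D_{ij}|=o(t).$$
A pair of $H$ that is not bad has $\sigma_{ij}\Theta_{ij}\ge\delta\theta/B=2t$. By Lemma 4, each such pair is confirmed with probability $1-o(1)$, and $\bar V=o_P(|H|)$. Thus $|\mathcal C|=(1-o_P(1))|H|$, and $\mathcal C$ is reported with probability tending to one. It misses $o_P(|E_\theta|)$ edges of $E_\theta$ and contains $o_P(s)$ false pairs. ∎

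The same matrix $A$ makes Corollary 1 informative. Suppose the graphical lasso set $H$ and the number $t$ satisfy the conditions of Lemma 4, and $d\log p/n=o(t)$. The last step of the proof then gives, uniformly in $k$,
$$|H_k\setminus\mathcal C|+\bar V\le\#\{ij\in H_k:\sigma_{ij}\Theta_{ij}<2t\}+o_P(|H|).$$
Up to a negligible term, the bound charges the path only for edges that are false or smaller than $2t$.

### 4.2 Degrees up to $n/\log p$

When $d\gg\sqrt{n/\log p}$, the bias in a single entry can be much larger than $\sqrt{\log p/n}$. The second term in the definition of $\omega_i$ handles this range.

**Theorem 3.** *There are constants $c,K>0$, depending only on $B$ and $q$, with the following property. Let $G$ have $s_0$ edges in all. Suppose $p\to\infty$, $d\log p\le cn$, (2) holds, and*
$$\theta^2\ge K\,\frac{s_0}{s}\,\frac{\log p}{n}.$$
*There is a polynomial time proposal, with $m=\lfloor n/2\rfloor$, for which, with probability tending to one, the report contains at least a fraction $1-q$ of $E_\theta$ with the correct signs.*

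*Proof.* Put $t=\theta/(4B)$, so that edges of $E_\theta$ have $|\Theta_{ij}|\ge4t$. Work on the event of Lemma 5. Summing its bound over the vertices that are not isolated in $G$ gives
$$\sum_{i\text{ not isolated}}|\hat a_i-\Theta_i|^2=O\Big(\frac{s_0\log p}{n}\Big)=O\Big(\frac{st^2}{K}\Big).\tag{6}$$

Let $U$ be the set of $i$ for which $\hat a_i$ has an off-diagonal entry of size at least $t$. An isolated vertex has $|\hat a_i-\Theta_i|=O(\lambda)$, so for large $K$ it is not in $U$. By (6), only $O(s/K)$ edges of $E_\theta$ have an endpoint outside $U$.

Take the matrix with columns $\hat a_i$, $i\in U$, and truncate its singular values at $1$. Use the result as the columns of $A$ indexed by $U$, and set the other columns to zero. Truncation is the Frobenius projection onto the operator norm unit ball, and this ball contains the corresponding columns of $\Theta$. So the error $\Delta=(A-\Theta)_{\cdot U}$ satisfies
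$$\|\Delta\|_F^2=O(st^2/K),\qquad\|\Delta\|\le2.$$
Since $D_{UU}=\Delta^\top\Sigma\Delta$, we also have $\|D_{UU}\|_F\le2B\|\Delta\|_F$.

Call a pair in $U$ *clean* if $|\Delta_{ij}|$, $|\Delta_{ji}|$ and $|D_{ij}|$ are all below $t/2$. All but $O(s/K)$ pairs in $U$ are clean.

Let $H_0$ consist of the pairs in $U$ for which $A_{ij}$ and $A_{ji}$ have a common sign $\sigma_{ij}$ and size at least $3t$. Prune it to obtain $H$. Every clean edge of $E_\theta$ lies in $H_0$ with the correct sign. Every clean pair of $H_0$ has
$$\sigma_{ij}\Theta_{ij}-|D_{ij}|\ge2t.$$
In particular, $H_0$ has $O(s/K)$ non-edges, and pruning deletes $O(s/K)$ pairs. For large $K$, $|H|\ge s/2$, and Lemma 4 applies.

Since $t_i\ge3t$ whenever $k_i>0$,
$$Q\le\frac{B^2\|\Delta\|_F^2}{9t^2}=O(s/K).$$
Lemma 4 now shows that $\bar V$ and $|H\setminus\mathcal C|$ are both at most $O(s/K)+o_P(|H|)$. It also shows that $\mathcal C$ contains, with the correct signs, all but $O(s/K)+o_P(|E_\theta|)$ edges of $E_\theta$. Taking $K$ large in terms of $B$ and $q$ completes the proof. ∎

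For an instance with large degree, let $M$ be the signed adjacency matrix of disjoint copies of $K_{d,d}$ covering all vertices, each signed by a Hadamard matrix. Take $\Theta=\frac23(I+M/(2\sqrt d))$. Then $B=3$, every edge has strength $1/(2\sqrt d)$, and Theorem 3 applies once $n$ exceeds a constant multiple of $d\log p$.

## 5. Necessity of the conditions

We now show that neither (1) nor (2) can be dropped. Only exact zeros of $\Theta$ are counted as false in this section, which makes the conclusions stronger.

Let $h=d+1$ be even, and let $h\theta\le1/4$. Put $\vartheta=\theta/(1-\theta)$, so that $h\vartheta\le1/2$. Arrange $u\le p/2$ vertices into disjoint cliques of size $h$. Give each clique the precision matrix $\Lambda=I+\vartheta\mathbf 1\mathbf 1^\top$, and let the other $p'=p-u$ variables be independent standard normals. Finally, multiply all variables by $3$, and call the resulting model $P$.

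This model has $6I\preceq\Sigma\preceq9I$ and $s=ud/2$ edges, each of strength $\theta$. Say that a procedure *succeeds* if it reports at least $90\%$ of these edges, and at most $10\%$ of its report lies outside them.

**Theorem 4.** *Let $q\le1/3$ and $p\to\infty$. Consider any procedure, with no limit on computation.*

*(a) Suppose it has $\mathbb P(\mathrm{FDP}>q)\le\alpha$ whenever $I\preceq\Sigma\preceq30I$. If $p\ge8n$ and $s(n\theta)^2/(pd)\to0$, it succeeds under $P$ with probability at most $\alpha+o(1)$.*

*(b) Suppose it has $\mathbb P(\mathrm{FDP}>q)\le\alpha$ for every $\Sigma\succ0$. If $p/n\to\infty$, the same conclusion holds for every $s$.*

*For a procedure that only has $\mathrm{FDR}\le q$ on the stated class, both parts hold with $3q$ in place of $\alpha$.*

*Proof.* In each part we construct a mixture of models, in each of which more than half the edges of $P$ are absent. Under any such model, a successful report has at least $0.4s$ false pairs among at most $s/0.9$, so its FDP is at least $0.36$. It is therefore enough to show two things: the mixture lies in the stated class with probability $1-o(1)$, and its data distribution is within $o(1)$ of that of $P$ in total variation.

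We work before the multiplication by $3$. Let $\phi_F$ denote the $N(0,I+F)$ density. For symmetric $F,F'$ with $\|F\|,\|F'\|<1$, direct integration gives
$$\int\phi_F\,\phi_{F'}/\phi_0=\det(I-FF')^{-1/2}.\tag{7}$$

(a) For each clique, independently draw
$$v=(\epsilon_1,-\epsilon_1,\dots,\epsilon_{h/2},-\epsilon_{h/2}),\qquad b\sim N(0,I_{p'}/p'),$$
where the $\epsilon_l$ are independent random signs. Put $w=v/\sqrt h$ and $\kappa=h\vartheta/(1+h\vartheta)\le1/3$. Since $\Lambda w=w$,
$$(\Lambda+\vartheta vv^\top)^{-1}=\Lambda^{-1}-\kappa ww^\top.$$
Let $Z\sim N(0,I_{p'})$ be the remaining variables. Generate the variables of the clique as
$$\sqrt\kappa\,(b^\top Z)\,w+e,\qquad e\sim N\big(0,(\Lambda+\vartheta vv^\top)^{-1}\big),$$
with independent errors $e$. The block of the joint precision matrix on this clique is $\Lambda+\vartheta vv^\top$. It vanishes on the $h^2/4$ pairs with $v_i\ne v_j$, which is more than half the pairs.

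We next check the eigenvalues. The vectors $b$ form the rows of a matrix with at most $p'/2$ rows. By (8) in the Appendix, its norm is at most $2$ with probability $1-o(1)$. On that event, the matrix $L$ regressing all the clique variables on $Z$ has $\|L\|^2\le4/3$. At $x=(x_U,z)$, the quadratic form of the precision matrix is at most
$$\tfrac32|x_U-Lz|^2+|z|^2\le\tfrac92|x|^2.$$
The variance of a unit linear combination is at most $(1+\|L\|^2)+1\le10/3$. After multiplication by $3$, the eigenvalues of $\Sigma$ lie in $[2,30]$.

Let $\mathbf Z$ be the $n\times p'$ data matrix of $Z$. It has the same law under $P$ and under the mixture. Put $F=\mathbf Z\mathbf Z^\top/p'-I_n$. Given $\mathbf Z$, the cliques are independent. Given also $v$, averaging over $b$ and whitening by $\Lambda^{1/2}$ makes the data of one clique Gaussian, with covariance
$$I+\kappa\,F\otimes ww^\top.$$
Under $P$, this covariance is $I$.

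Since $n\le p'/4$, (8) gives $\|F\|\le3/2$ with probability $1-o(1)$. Also $\mathbb E\|F\|_F^2=n(n+1)/p'$, and $u=2s/d$. So by hypothesis, $u\vartheta^2\|F\|_F^2\to0$ in probability.

Fix $\mathbf Z$ with $\|F\|\le3/2$ and $u\vartheta^2\|F\|_F^2\le1/8$. Let $\gamma_1,\dots,\gamma_n$ be the eigenvalues of $F$, and let $w'$ be an independent copy of $w$. By (7), the second moment of the likelihood ratio for one clique is
$$\mathbb E\prod_{l=1}^n\big(1-\kappa^2(w^\top w')^2\gamma_l^2\big)^{-1/2}\le\mathbb E\exp\big(\kappa^2\|F\|_F^2(w^\top w')^2\big).$$
Here $w^\top w'$ is an average of $h/2$ independent signs, so it is sub-Gaussian with variance parameter $2/h$. Therefore
$$\mathbb Ee^{y(w^\top w')^2}\le(1-4y/h)^{-1/2}\le e^{4y/h}\qquad\text{for }0\le y\le h/8.$$
Apply this with $y=\kappa^2\|F\|_F^2\le h^2\vartheta^2\|F\|_F^2$, and multiply over the $u/h$ cliques. The conditional $\chi^2$ divergence is at most
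$$\exp(4u\vartheta^2\|F\|_F^2)-1,$$
which tends to zero in probability. Hence the total variation distance tends to zero.

(b) Fix one sign vector $v$ as above in each clique, and concatenate these into $v_U$. Let $z$ be uniform on the unit sphere of $\mathbb R^{p'}$. Put $y=(\sqrt\vartheta\,v_U,Rz)$, where $R$ is so large that $c=u\vartheta/(u\vartheta+R^2)$ satisfies $nc\to0$.

The precision matrix $\Theta+yy^\top$ again vanishes on more than half the edges of $P$. Since $\Theta y=y$, its covariance after whitening by $\Theta^{1/2}$ is $I-\gamma ww^\top$, where now $w=y/|y|$ and $0<\gamma<1$.

For two independent draws, $w^\top w'=c+(1-c)\zeta$ with $\zeta=z^\top z'$. Hence
$$1-(w^\top w')^2\ge(1-c)^2(1-\zeta^2).$$
The variable $1-\zeta^2$ has the $\mathrm{Beta}((p'-1)/2,1/2)$ law, which is stochastically larger than $\mathrm{Beta}((p'-1)/2,1)$. By (7),
$$1+\chi^2\le(1-c)^{-n}\,\mathbb E(1-\zeta^2)^{-n/2}\le(1-c)^{-n}\frac{p'-1}{p'-1-n}\longrightarrow1.$$
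This proves (b). ∎

Theorems 2 and 4 together place the transition at $s\asymp pd/(n\theta)^2$, throughout the range of Theorem 2 in which $(d+1)\theta\le1/4$. For edges near the detection threshold, the critical number of edges is of order $pd/(n\log p)$.

## 6. Discussion

High dimensional inference for edges has generally treated sparsity as a condition for validity. For the false discovery proportion, it is needed only for power, provided there is a known noise floor and the graph has enough edges. The resulting bound can be attached to any estimator, and it gives a stopping rule for the graphical lasso that covers edges inside components.

The results have several limits. The noise floor must be supplied by the user, and Theorem 4(b) shows that it cannot simply be discarded. The constants in $\bar V$ come from Chebyshev's and Markov's inequalities. They are conservative, and we have not studied the method numerically. Theorems 2 and 3 use proposals built from CLIME, and we do not claim that the graphical lasso orders edges as well as these do. Finally, we have not shown that (2) is necessary when $d\theta$ is large, and we do not know whether the constant of Theorem 2 is attainable for the degrees of Theorem 3.

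## Appendix: Supporting Lemmas

We use the following bound of Davidson and Szarek (2001). If $\mathbf Z$ is an $N\times k$ standard Gaussian matrix with $N\ge k$, then with probability at least $1-2e^{-x^2/2}$,
$$\text{all its singular values lie within }\sqrt k+x\text{ of }\sqrt N.\tag{8}$$

### A.1 The holdout statistics

In Lemmas 1–4, the proposal is held fixed.

**Lemma 1.** *If $\epsilon_m<1$, each pair of $H$ is covered with probability at least $1-\beta$.*

*Proof.* Restrict $\Gamma$ and $\hat\Gamma$ to the indices $i,j$. By (8), with probability at least $1-\beta$,
$$(1-\epsilon_m)^2\Gamma\preceq\hat\Gamma\preceq(1+\epsilon_m)^2\Gamma.$$
Then $-\eta\hat\Gamma\preceq\Gamma-\hat\Gamma\preceq\eta\hat\Gamma$. Thus $\Gamma-\hat\Gamma=\hat\Gamma^{1/2}M\hat\Gamma^{1/2}$ for some $M$ with $\|M\|\le\eta$. The Cauchy–Schwarz inequality bounds the off-diagonal entry as required. ∎

**Lemma 2.** *Let $x=\nu/(m-1)$, with $\nu$ as in the proof of Theorem 1. For $\delta\in(0,1)$, with probability at least $1-\delta$,*
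$$|\hat Q-Q|\le\frac Q2+\frac{9x}{2\delta}.$$

*Proof.* The matrices $\xi_r$ are independent, with mean $\mu=(\Sigma A-I)\Omega^{1/2}$, and $\|\mu\|_F^2=Q$. Let $\mathcal K$ be their covariance operator, and put $\Gamma_\omega=\Omega^{1/2}\Gamma\Omega^{1/2}$.

A Gaussian quadratic form satisfies $\operatorname{Var}(X^\top NX)\le2\|\Sigma^{1/2}N\Sigma^{1/2}\|_F^2$. Taking $N=M\Omega^{1/2}A^\top$ gives, for every matrix $M$,
$$\langle M,\mathcal KM\rangle\le2\operatorname{tr}(M^\top\Sigma M\Gamma_\omega).$$
So $0\preceq\mathcal K\preceq2\,\Sigma\otimes\Gamma_\omega$. The Hilbert–Schmidt and operator norms of $\mathcal K$ are therefore at most $2\nu$.

Writing $\xi_r=\mu+(\xi_r-\mu)$ shows that $\mathbb E\hat Q=Q$ and
$$\operatorname{Var}\hat Q=\frac{4\langle\mu,\mathcal K\mu\rangle}{m}+\frac{2\operatorname{tr}\mathcal K^2}{m(m-1)}\le8x(Q+x).$$
By Chebyshev's inequality, with probability at least $1-\delta$,
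$$|\hat Q-Q|\le\sqrt{8x(Q+x)/\delta}\le\frac{Q+x}2+\frac{4x}\delta.\qquad∎$$

**Lemma 3.** *We have $\mathbb E\hat\nu\le2\nu$ and $\mathbb P(\hat\nu<\nu)\le2e^{-\lfloor m/2\rfloor/72}$.*

*Proof.* Let $N=(X_1^\top X_2)^2$. Then $\mathbb EN=\|\Sigma\|_F^2$. Conditioning on $X_2$ gives
$$\mathbb EN^2=3\,\mathbb E(X_2^\top\Sigma X_2)^2\le9(\mathbb EN)^2.$$
Since $N\ge0$, for $y>0$,
$$\mathbb Ee^{-yN/\mathbb EN}\le1-y+\tfrac92y^2\le e^{-y+9y^2/2}.$$
Chernoff's bound with $y=1/18$ gives $\mathbb P(\hat\nu_X<\|\Sigma\|_F^2/2)\le e^{-\lfloor m/2\rfloor/72}$. The same argument applies to $\hat\nu_Y$, whose mean is $\|\Gamma_\omega\|_F^2$. This proves the tail bound. The bound on the mean follows from the Cauchy–Schwarz inequality. ∎

**Lemma 4.** *Suppose $I\preceq\Sigma\preceq BI$, $\|A\|\le2$, $\max_ik_i\le2d$, $t\le1$ and $\beta=1/(mt^2)$. Suppose also that*
$$mt^2\to\infty,\qquad\frac{|H|(mt)^2}{pd}\to\infty.$$
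*Then $\bar V\le3Q+o_P(|H|)$. Moreover, each $ij\in H$ with $\sigma_{ij}\Theta_{ij}-|D_{ij}|\ge3t/2$ is confirmed with probability $1-o(1)$, uniformly in $ij$.*

*Proof.* We have $\|\Sigma\|_F\le B\sqrt p$ and $\Gamma_\omega\preceq4B\Omega$. Also $\sum_i\omega_i^2\le\sum_ik_i^2/t^2\le4d|H|/t^2$. Hence
$$\frac\nu m\le\frac{8B^2\sqrt{pd|H|}}{mt}=o(|H|).$$
Lemma 2 gives $2\hat Q\le3Q+O_P(\nu/m)$, and Lemma 3 gives $\hat\nu=O_P(\nu)$. Since $\beta\to0$, the first claim follows.

By (3), a pair as in the second claim is confirmed unless
$$|\hat\Gamma_{ij}-\Gamma_{ij}|+\eta(\hat\Gamma_{ii}\hat\Gamma_{jj})^{1/2}>t/2.$$
As $\Gamma_{ii}\le4B$, the left side has mean $O(m^{-1/2}+\eta)$. This is $o(t)$, because $\eta=O(\sqrt{\log(mt^2)/m})$. Markov's inequality completes the proof. ∎

### A.2 The initial estimator

Let $S$ be the uncentered covariance matrix of $n'\ge n/2$ training observations. Let $\hat a_i$ minimize $|a|_1$ subject to $|Sa-e_i|_\infty\le\lambda$, where $\lambda=C_0\sqrt{\log p/n}$. Let $d_i$ be the degree of $i$ in $G$. The next lemma is standard, and we include the argument for completeness.

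**Lemma 5.** *Suppose $I\preceq\Sigma\preceq BI$, $p\to\infty$ and $d\log p\le cn$, where $c$ is small and $C_0$ is large in terms of $B$. With probability tending to one,*
$$|\hat a_i-\Theta_i|\le256\lambda\sqrt{d_i+1}\quad\text{for all }i,$$
*and (4) holds.*

*Proof.* The entries of $S\Theta_i-e_i$, and the numbers $W_{ij}$, are averages of centered products of Gaussian variables with variances at most $B$. By Bernstein's inequality and a union bound, all of them are at most $\lambda$ in size with probability tending to one.

Raskutti, Wainwright and Yu (2010, Theorem 1) show that, with probability at least $1-c_1e^{-c_2n'}$ for absolute constants $c_1,c_2>0$, every vector $v$ satisfies
$$\sqrt{v^\top Sv}\ge\tfrac14|\Sigma^{1/2}v|-9\sqrt{\max_j\Sigma_{jj}}\,\sqrt{\frac{\log p}{n'}}\,|v|_1.$$

Work on these events, and put $\Delta_i=\hat a_i-\Theta_i$. Since $\Theta_i$ is feasible, $|\hat a_i|_1\le|\Theta_i|_1$. This gives
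$$|\Delta_i|_1\le2\sqrt{d_i+1}\,|\Delta_i|,\qquad|S\Delta_i|_\infty\le2\lambda.$$
For small $c$, it follows that
$$\frac{|\Delta_i|^2}{64}\le\Delta_i^\top S\Delta_i\le4\lambda\sqrt{d_i+1}\,|\Delta_i|.$$
This proves the first claim, and also shows that $|\Delta_i|_1=O(d\lambda)$.

Finally, expanding $T_{ij}$ gives
$$T_{ij}=\Theta_{ij}-W_{ij}-\Delta_i^\top(S\Theta_j-e_j)-\Delta_j^\top(S\Theta_i-e_i)-\Delta_i^\top S\Delta_j.$$
The last three terms total at most $4\lambda\max_i|\Delta_i|_1=O(d\lambda^2)$ in size. ∎
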